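\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem*{theo_nn}{Theorem}
\newtheorem*{cor_nn}{Corollary}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{exem}[theo]{Example}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal{A}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\F}{\mathcal{F}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Kan}{\mathcal{K}^{\mathrm{an}}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\kt}{\tilde{k}}

\begin{document}

\title[Subanalytic geometry or arithmetic]{Subanalytic geometry or arithmetic: a dichotomy for non-archimedean analytic functions}
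\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a complete algebraically closed non-archimedean field of positive residue characteristic, such as $\Cp$. We adjoin to $k$ an arbitrary set of analytic functions on affine spaces, open or closed polydiscs, or other semialgebraic domains, and we prove that only two things can happen. Either the resulting structure interprets arithmetic, or it is $C$-minimal and all its definable sets, in particular all images, are described by inequalities between analytic functions. No hypothesis of boundedness, overconvergence or Noetherianity is made. Every transcendental entire function, and the $p$-adic logarithm, fall on the first side. For power series on unit polydiscs with coefficients in a discretely valued subfield, the second side consists exactly of the separated power series of Lipshitz.
\end{abstract}

\maketitle
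\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection*{Motivations}
In all this text $k$ is an algebraically closed field, complete for a non-trivial non-archimedean absolute value, with valuation ring $k^\circ$ and residue field $\kt$.

Subanalytic geometry aims at describing the images of analytic maps, as the theorems of Chevalley and Tarski do for polynomial maps. After the work of Denef and van den Dries over $\Z_p$ \cite{DvdD}, this was achieved over $k$ by Lipshitz and Robinson for separated power series \cite{Lip,LR98,LR00}, and by Schoutens for overconvergent ones \cite{Sch}. Martin \cite{Mar} corrected the overconvergent theory and gave it a geometric form in Berkovich spaces. Cluckers and Lipshitz \cite{CL11} gathered these theories in one axiomatic framework.

Each of these works starts by selecting rings of power series with Weierstrass division and a strong Noetherian property. This leaves out many basic functions: the logarithm on the open unit disc, theta functions, and all transcendental entire functions. Over $\mathbb{R}$ the corresponding restriction can be relaxed, since the global exponential may be added to subanalytic geometry without destroying its finiteness properties \cite{Wil,vdDM}. Cluckers and Loeser \cite[7.3]{CLo} raised the problem of finding a tame expansion of a valued field by a non-trivial entire function. So one would like to know \emph{which} analytic functions admit a subanalytic geometry, and whether there is a weaker but still reasonable geometry for the others. When $\kt$ has positive characteristic, we show that the functions which do not admit a subanalytic geometry always encode arithmetic.

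\subsection*{Definable subsets}
A \emph{semialgebraic domain} is a reduced analytic subspace of the Berkovich affine space $\Aff^n$ cut out by finitely many conditions
\begin{equation}\tag{$*$}\label{cond}
f=0,\qquad |f|<|g|,\qquad |f|\leq|g|\neq 0,
\end{equation}
where $f,g$ are polynomials. Products of affine lines, discs and annuli with radii in $|k^\times|$ are examples. Given a set $\F$ of analytic functions on semialgebraic domains, we write $k_\F$ for the valued field $k$ expanded by these functions. Its definable sets are obtained from the graphs of the elements of $\F$ and from semialgebraic sets by products, boolean operations and projections. Parameters are always allowed.

An expansion of the valued field $k$ is \emph{$C$-minimal} \cite{HM,MS} if, in each of its elementary extensions, every definable subset of the line is a finite boolean combination of balls. This is the counterpart of o-minimality. It is \emph{uniformly finite} if the finite members of any definable family of subsets of $k$ have bounded cardinality. At the other extreme, it \emph{interprets arithmetic} if it interprets $(\N,+,\cdot)$. In that case its theory is undecidable and has the independence property, that is, it is not NIP.

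\subsection*{Results of this text}
Our main result is the following dichotomy.

\begin{theo_nn}[\ref{main}]
Assume that $\kt$ has characteristic $p>0$, and let $\F$ be any set of analytic functions on semialgebraic domains. Exactly one of the following holds.
\begin{enumerate}
\item The structure $k_\F$ interprets arithmetic.
\item The structure $k_\F$ is $C$-minimal, and each definable subset of $k^n$ is constructible.
\end{enumerate}
\end{theo_nn}

A \emph{constructible} set is a finite union of sets obtained from $\Aff^n$ by imposing successively conditions \eqref{cond}, where now $f$ and $g$ are definable analytic functions on the space produced by the previous conditions (definition \ref{defpiece}). Thus (2) contains a theorem of the complement and a description of images. In particular, if $k_\F$ is NIP, or decidable, then it is automatically $C$-minimal.

The theorem is a special case of a statement on \emph{all} expansions of $k$: if such an expansion does not interpret arithmetic, then the analytic functions which it defines generate a $C$-minimal structure with quantifier elimination (theorems \ref{wild} and \ref{qe}).

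For the usual functions it is easy to tell which case occurs.

\begin{cor_nn}[\ref{entire}, \ref{discrete}]
Assume that $\kt$ has characteristic $p>0$.
\begin{enumerate}
\item If $f$ is an entire function on $\Aff^n$ and is not a polynomial, then $k_{\{f\}}$ interprets arithmetic.
\item Let $\F$ consist of analytic functions on products of open and closed unit discs, with coefficients in a complete discretely valued subfield of $k$. If each of them is bounded, they are separated power series in the sense of Lipshitz. Otherwise $k_\F$ interprets arithmetic.
\end{enumerate}
\end{cor_nn}

For instance, the valued field $\Cp$ with the function $\log(1+T)$ on the open unit disc is undecidable. So the real exponential field has no analogue for the $p$-adic logarithm, and for series with coefficients in $\mathbb{Q}_p$ the theory of Lipshitz cannot be enlarged.

\subsection*{Ideas behind the proofs}
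An invertible analytic function on the circle $|T|=1$ has a degree, which we call its \emph{slope}. The dichotomy is decided by whether slopes are bounded in definable families.

Suppose that they are not. As $\Z_p$ is compact, there are two distinct slopes whose difference is divisible by a large power of $p$. Divide the two corresponding functions and restrict the quotient to a disc of radius slightly less than $1$. After normalization, it reduces to a large power of the Frobenius of $\kt$. With infinitely many uniformly definable powers of Frobenius we can code all finite subsets of $\overline{\FF}_p$.

Suppose that they are. We then have no Noetherian ring at our disposal, and the bound on slopes has to replace it. On a disc, this bound says that finitely many Taylor coefficients control the size of a function. On an annulus the Laurent coefficients need not be definable, but we can approximate the relevant ones by interpolation on the middle circle. Slopes do not control the degree of the reduction of a function on a closed disc. We bound this degree by a separate induction on the parameters, which uses that the functions are analytic in all variables jointly.

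\subsection*{Organisation of the paper}
Section \ref{s1} introduces constructible subsets and slopes. Section \ref{s2} treats unbounded slopes. Section \ref{s3} treats bounded slopes and is valid in every residue characteristic. In section \ref{s4} we deduce the dichotomy and apply it to explicit classes of functions.

\subsection*{Contribution of this text}
The theorems of \cite{Lip,LR98,Sch,CL11,CH} deduce tameness from algebraic properties of given rings of series, and \cite{EV} studies tame expansions of $\Cp$ by particular analytic functions. In the other direction, Cubides Kovacsics and Delon \cite{CD} proved that $C$-minimal expansions of $\Cp$ are polynomially bounded, and Oswal \cite{Osw} proved a Liouville theorem and a Chow theorem under a hypothesis close to $C$-minimality. Those works assume minimality, whereas we derive it from the mere absence of arithmetic.

Several of our tools are borrowed. Eliminating a variable by Weierstrass preparation is the method of \cite{DvdD}. Enlarging the language by definable analytic functions is an idea of Lipshitz and Robinson \cite{LR00}, and the analysis of functions of one variable over a non-standard model follows \cite{LR98,CL11}. Our pieces are modelled on the constructible data of \cite{Mar}. Coding finite sets by the solvability of an equation in a large finite field goes back to Duret \cite{Dur}; see \cite{Zou} for a closely related interpretation of arithmetic. What we believe to be new is the construction of Frobenius from slopes, quantifier elimination under the sole assumption of bounded slopes, and the resulting dichotomy.

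Two limits should be stated. In residue characteristic $0$ we prove that $C$-minimality of $k_\F$ is equivalent to uniform finiteness, but we do not know whether its failure forces arithmetic. Also, the arithmetic we find lives in the residue field, so we do not exclude relative notions of tameness, like that of \cite{CLo}, which allow an arbitrary structure there.

\section{Constructible subsets and slopes}\label{s1}

We fix an expansion $\K$ of the valued field $k$, and \emph{definable} refers to $\K$. Affinoid means strictly $k$-affinoid. Our analytic spaces are Berkovich spaces \cite{Ber} in which every point has an affinoid neighbourhood. We write $\B$ and $\D$ for the closed and open unit discs.

We use the following standard facts. On an affinoid space, the supremum of an analytic function is attained at a $k$-point. On a reduced affinoid algebra the supremum norm is a complete norm defining the topology \cite[6.2]{BGR}. Analytic domains of reduced spaces are reduced. A non-empty semianalytic subset of an affinoid space contains a $k$-point \cite[2.4]{Mar}.

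\subsection{Pieces}

\begin{defi}\label{defpiece}
We define by induction the \emph{pieces} of $\Aff^n$. They are reduced analytic spaces $X$ with a monomorphism to $\Aff^n$, such that $X(k)$ is definable. For a piece $X$, we let $\A(X)\subseteq\OO(X)$ be the ring of analytic functions whose restriction to $X(k)$ is definable.

The space $\Aff^n$ is a piece. If $X$ is a piece and $f,g\in\A(X)$, then the reduced closed subspace $\{f=0\}$ of $X$ and the analytic domains $\{|f|<|g|\}$ and $\{|f|\leq|g|\neq0\}$ of $X$ are pieces.

A subset of $k^n$ is \emph{constructible} if it is a finite union of sets $X(k)$, with $X$ a piece.
\end{defi}

\begin{lemme}\label{factor}
Let $X$ be a piece of $\Aff^n$.
\begin{enumerate}
\item If $W$ is a reduced analytic space, a morphism $\varphi:W\to\Aff^n$ with $\varphi(W(k))\subseteq X(k)$ factors through $X$.
\item If $Y$ is a piece and $\varphi\in\A(Y)^n$, there is a piece $Y'\subseteq Y$ with $Y'(k)=\varphi^{-1}(X(k))$, and $f\circ\varphi\in\A(Y')$ for all $f\in\A(X)$.
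\end{enumerate}
\end{lemme}

\begin{proof}
We argue by induction on the construction of $X$. Let $X$ be cut out in $X_0$ by one condition on $f,g\in\A(X_0)$.

(1) The map $\varphi$ factors through $X_0$. If the condition is $f=0$, then $f\circ\varphi$ vanishes on $W(k)$, so it is zero. In the two other cases, the locus where the condition fails is semianalytic in each affinoid domain of $W$ and has no $k$-point, so it is empty.

(2) Let $Y_0$ be the piece given by induction for $X_0$. Impose on $f\circ\varphi$ and $g\circ\varphi\in\A(Y_0)$ the condition defining $X$, and apply (1).
\end{proof}

In particular a piece is determined by its $k$-points, an intersection of two pieces is a piece, and $Y\times\Aff^m$ is a piece if $Y$ is.

\begin{defi}
We let $\Kan$ be the ring $k$ equipped with the relation $|x|\leq|y|$ and with a symbol for each $f\in\A(X)$, for each piece $X$. The symbol is interpreted as $f$ on $X(k)$ and as $0$ elsewhere.
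\end{defi}

This is a reduct of $\K$. Its language contains constants for the elements of $k$, the inverse function, and the indicator function of each piece. If $\K=k_\F$, then $\K$ and $\Kan$ have the same definable sets, because semialgebraic domains are pieces.

\begin{lemme}\label{boolean}
The constructible subsets of $k^n$ are exactly the sets defined by quantifier-free formulas of $\Kan$.
\end{lemme}

\begin{proof}
The negations of the three conditions \eqref{cond} are, in the same order,
\[ 0<|f|,\qquad |g|\leq|f|\neq0\ \text{ or }\ f=g=0,\qquad |g|<|f|\ \text{ or }\ g=0.\]
By induction the complement of a piece is constructible, so constructible sets form a boolean algebra. By lemma \ref{factor} and induction on terms, for each term there is a finite covering of $k^n$ by pieces $X$ on which the term is given by an element of $\A(X)$. Hence atomic formulas define constructible sets. The converse is clear.
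\end{proof}

\subsection{Slopes}
An invertible analytic function on the circle $\{|T|=1\}$ can be written $aT^w(1+h)$ with $a\in k^\times$, $w\in\Z$ and $\|h\|<1$. We call $w$ its \emph{slope}.

\begin{defi}
We say that $\K$ has \emph{bounded slopes} if the following holds. Let $(f_s)_{s\in\Sigma}$ be a definable family of maps $\{T\in k \mid |T|=1\}\to k$, each of which is an invertible analytic function on the circle. Then the slopes of the $f_s$ form a finite set.
\end{defi}

\begin{lemme}\label{uf}
If $\K$ is uniformly finite, it has bounded slopes.
\end{lemme}

\begin{proof}
Let $f_s$ have slope $w$. One of the functions $f_s$, $Tf_s$ has a slope $w'\in\{w,w+1\}$ which is non-zero in $\kt$. Call it $g$. The reduction of $g/g(1)$ is $T^{w'}$, so by Hensel's lemma the equation $g(T)=g(1)$ has exactly $|w'|$ solutions on the circle. These finite sets belong to a definable family.
\end{proof}

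Let $Y$ be a piece, let $r\in\A(Y)$ satisfy $|r|<1$ on $Y(k)$, and consider the piece
\[C=\{(x,T)\in Y\times\Aff^1 \mid |r(x)|<|T|<1\}.\]
Above an affinoid domain $V$ of $Y$, it contains the product of $V$ with a circle of constant radius. So each $f\in\OO(C)$ has a Laurent expansion $\sum_{n\in\Z}a_nT^n$ with $a_n\in\OO(Y)$. For $x\in Y(k)$ and $|r(x)|<\sigma<1$ we write $f_x=f(x,\cdot)$ and $\|f_x\|_\sigma=\max_n|a_n(x)|\sigma^n$.

\begin{lemme}\label{slopes}
Assume that $\K$ has bounded slopes and that $f\in\A(C)$. There is an integer $d\geq1$ with the following properties.
\begin{enumerate}
\item If $x\in Y(k)$, $f_x\neq0$, $|r(x)|<\sigma<1$ and $|n|>d$, then $|a_n(x)|\sigma^n<\|f_x\|_\sigma$.
\item If $r=0$, then $a_n=0$ for $n<-d$, all the $a_n$ belong to $\A(Y)$, and $|a_n|\leq\max_{|i|\leq d}|a_i|$ on $Y(k)$ for all $n$.
\end{enumerate}
\end{lemme}

\begin{proof}
Consider the pairs $(x,\rho)$ such that $|r(x)|<|\rho|<1$ and $f_x$ has no zero of absolute value $|\rho|$. The functions $f_x(\rho T)$ form a definable family of invertible functions on the circle, so their slopes lie in some interval $[-d,d]$.

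If $f_x\neq0$, then $\log\|f_x\|_\sigma$ is a convex piecewise affine function of $\log\sigma$. Since $|k^\times|$ is dense, its slopes are among those just considered. An index $n$ which realizes the maximum at $\sigma$ lies between the left and right slopes at $\sigma$. This proves (1).

Let $r=0$. Letting $\sigma$ tend to $0$ in (1) gives $a_n=0$ for $n<-d$, and letting $\sigma$ tend to $1$ gives the inequality. Finally $a_n=\lim_{T\to0}T^{-n}(f-\sum_{i<n}a_iT^i)$ is definable by induction on $n$.
\end{proof}

Part (2) applies in particular, by restriction, to functions on $Y\times\D$ or $Y\times\B$.

\section{Unbounded slopes and arithmetic}\label{s2}

In this section $\kt$ has characteristic $p>0$. We denote by $\FF$ the algebraic closure of $\FF_p$ in $\kt$.

\subsection{Powers of Frobenius}

\begin{prop}\label{frob}
If $\K$ does not have bounded slopes, there is an infinite set $J\subseteq\N$ and a definable family of maps $\kt\to\kt$ whose members are exactly the maps $T\mapsto T^{p^j}$ for $j\in J$.
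\end{prop}

\begin{proof}
Let $(f_s)$ be a definable family with infinitely many slopes. For two parameters $s,s'$ and for $\rho\in k$ with $|\rho|<1$, set
\[ g(T)=\frac{f_s(T)\,f_{s'}(1)}{f_{s'}(T)\,f_s(1)},\qquad G(T)=\frac{g(1+\rho T)-1}{g(1+\rho)-1}.\]
When $g(1+\rho)\neq1$, the function $G$ is analytic on $\B$. We keep the triples $(s,s',\rho)$ for which $G$ is defined, maps $k^\circ$ into $k^\circ$, and induces a field automorphism of $\kt$. This is a definable condition. The automorphism is given by a polynomial, namely the reduction of $G$. Being multiplicative and additive, this polynomial is $T^{p^j}$ for some $j\geq0$. It remains to see that $j$ can be arbitrarily large.

Fix $N$. Among infinitely many integers, two are congruent modulo $p^N$. So we can choose $s,s'$ such that $g$ has slope $mq$, where $q=p^j$, $j\geq N$, and $m\in\Z$ is prime to $p$. As $g(1)=1$, we have $g=T^{mq}(1+h)$ with $\|h\|<1$. Choose $\rho$ such that
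\[\max(\|h\|,|p|)<|\rho|^q<1.\]
The polynomial $(1+\rho T)^q-1-\rho^qT^q$ has Gauss norm at most $|p|$. Therefore
\[\|g(1+\rho T)-1-m\rho^qT^q\|\leq\max(\|h\|,|p|,|\rho|^{2q})<|m\rho^q|.\]
Hence $G$ is defined and its reduction is $T^q$.
\end{proof}

\subsection{Coding finite sets}

\begin{theo}\label{wild}
If $\kt$ has characteristic $p>0$ and $\K$ does not have bounded slopes, then $\K$ interprets arithmetic.
\end{theo}

\begin{proof}
Step 1. For $i<j$ in the set $J$ of proposition \ref{frob}, the equalizer of $T^{p^i}$ and $T^{p^j}$ is the field with $p^{j-i}$ elements. This gives a definable family $\Phi$ of finite subfields of $\FF$. As $J$ is infinite, every positive integer divides some $j-i$. So every finite subset of $\FF$ lies in a member of $\Phi$.

Step 2. For $F_0,F\in\Phi$ and $b,u\in\kt$, consider the finite set
\[ S(F_0,F,b,u)=\{c\in F_0\mid \exists z\in F,\ u=(b-c)(z^p-z)\}.\]
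We claim that every finite $S\subseteq\FF$ has this form. Choose $F_0\in\Phi$ containing $S$, then $b\in\FF$ of degree greater than $\#F_0$ over $F_0$, then $F\in\Phi$ containing $F_0(b)$.

The elements $1/(b-c)$, for $c\in F_0$, are linearly independent over $\FF_p$. Indeed, clearing denominators in a linear relation gives a polynomial over $F_0$ of degree less than $\#F_0$ which vanishes at $b$. This polynomial is zero, and evaluating it at each $c$ shows that the relation is trivial.

So there is a linear form $\ell:F\to\FF_p$ which vanishes at $1/(b-c)$ exactly when $c\in S$. Write $\ell(x)=\mathrm{Tr}_{F/\FF_p}(ux)$ with $u\in F$. The kernel of the trace is $\{z^p-z\mid z\in F\}$, so $S=S(F_0,F,b,u)$.

Step 3. If $b'\in\FF$ has degree at least $n$ over $F_0$, the map $(c_1,\dots,c_n)\mapsto\sum c_i{b'}^{\,i-1}$ is injective on $F_0^n$. Taking preimages of the sets of step 2 under such maps, we see that for each $n$ the finite subsets of $\FF^n$ form a definable family. Thus we can quantify over finite relations on $\FF$.

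We interpret $\N$ as the set of finite subsets of $\FF$ modulo the existence of a bijection. Addition is given by disjoint unions. The relation $\#S_1\cdot\#S_2=\#S_3$ says that some finite subset of $\FF^3$ is the graph of a bijection $S_1\times S_2\to S_3$.
\end{proof}

\section{Bounded slopes and quantifier elimination}\label{s3}

In this section the characteristic of $\kt$ is arbitrary and \emph{$\K$ has bounded slopes}. We fix an elementary extension $M$ of $\Kan$. It is an algebraically closed valued field, in general of higher rank, and we keep the notation $|\cdot|$. All analytic arguments will take place over $k$. Only first-order statements will be transferred to $M$.

\subsection{Localization}
A substructure $E$ of $M$ is a subfield containing $k$. A \emph{pointed piece over $E$} is a pair $(Y,e)$, where $Y$ is a piece and $e$ is a tuple of elements of $E$ which satisfies the formula defining $Y(k)$. We then write $e\in Y$. By lemma \ref{factor}, the substructure $E\langle y\rangle$ generated by $E$ and an element $y\in M$ is the set of all $f(e,y)$, where $e$ is a tuple in $E$, $X$ is a piece containing $(e,y)$, and $f\in\A(X)$.

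A \emph{localization} of $(Y,e)$ is a pointed piece $(Y',e')$ over $E$ with a morphism $\pi:Y'\to Y$, whose components are in $\A(Y')$, such that $\pi(e')=e$. To \emph{localize} means to replace $(Y,e)$ by a localization and all data by their pullbacks, without changing notation. We will constantly use two remarks.
\begin{itemize}
\item After localizing, finitely many given elements of $E$ are the values at $e$ of elements of $\A(Y)$, which we denote by the same letters. It suffices to pass to $Y\times\Aff^m$.
\item After localizing, finitely many given relations $f=g$, $|f|<|g|$ or $|f|\leq|g|$ between elements of $\A(Y)$ which hold at $e$ hold on all of $Y(k)$. It suffices to impose them, using $f=g=0$ for the last one if $g(e)=0$.
\end{itemize}
In particular, an element of $\A(Y)$ which is non-zero at $e$ can be made invertible.

\begin{defi}
A family $(a_j)$ in $\OO(Y)$ is \emph{null} if, for each affinoid domain $V\subseteq Y$ and each $\varepsilon>0$, only finitely many $a_j$ have supremum greater than $\varepsilon$ on $V$.

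A substructure $E$ has \emph{property} (N) if the following holds for each pointed piece $(Y,e)$ over $E$ and each null family $(a_j)$ in $\OO(Y)$ with $|a_j|\leq1$ on $Y(k)$: after localizing, all but finitely many $a_j$ satisfy $|a_j|<1$ on $Y(k)$.
\end{defi}

The $a_j$ are not required to be definable. Since affinoid spaces are compact, the pullback of a null family is null. The field $k$ has property (N), as one sees by localizing to a point. The union of a chain of substructures with property (N) has property (N).

\begin{lemme}\label{hensel}
Every substructure $E$ of $M$ is henselian.
\end{lemme}

\begin{proof}
By \cite[4.1.3]{EP}, it suffices to show that each polynomial $T^m+T^{m-1}+\sum_{i\leq m-2}a_iT^i$ with $m\geq2$, $a_i\in E$ and $|a_i|<1$ has a root in $E$. Over $k$, such a polynomial has a unique root with residue $-1$, given by a power series in the $a_i$ with integer coefficients. This root is an element of $\A(\D^{m-1})$, and $E$ is closed under it.
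\end{proof}

\subsection{Cells}
Let $E$ be a substructure and $y\in M\setminus E$. We consider four situations. The first one is:
\begin{itemize}
\item[(R)] $y$ is algebraic over $E$.
\end{itemize}
In the three others we assume that $E$ is algebraically closed and has property (N). One of the following then holds.
\begin{itemize}
\item[(D)] For each $c\in E$ we have $|y-c|\in|E^\times|$, and there is $c'\in E$ with $|y-c'|<|y-c|$.
\item[(A)] For some $c\in E$ we have $|y-c|\notin|E^\times|$.
\item[(G)] For some $c\in E$ and $\rho\in E^\times$, the element $(y-c)/\rho$ has absolute value $1$ and its residue is transcendental over the residue field of $E$.
\end{itemize}

\begin{defi}
Let $(Y,e)$ be a pointed piece over $E$ and let $z$ be the coordinate of $\Aff^1$. Let $T$ denote a function $(z-c)/\rho$, with $c\in\A(Y)$ and $\rho\in\A(Y)^\times$. In situation (A) we also allow $T=\rho/(z-c)$. Put $t=T(e,y)$. A \emph{cell around $y$} is a piece $C\subseteq Y\times\Aff^1$ which contains $(e,y)$ and has the following form, according to the situation.
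\begin{itemize}
\item[(R)] $C=\{P(z)=0\}$, where $P\in\A(Y)[z]$ is monic and specializes at $e$ to the minimal polynomial of $y$.
\item[(D)] $C=\{|T|\leq1\}$.
\item[(A)] $C=\{|r|<|T|<1\}$, where $r\in\A(Y)$, $|r|<1$ on $Y(k)$, and $|t|\notin|E^\times|$.
\item[(G)] $C=\{|Q(T)|=1\}$, where $Q\in\A(Y)[T]$ is monic of degree $m\geq1$ with coefficients bounded by $1$ on $Y(k)$, and $t$ has transcendental residue.
\end{itemize}
To \emph{shrink} $C$ means to localize $(Y,e)$ and to replace $C$ by a cell around $y$ contained in its pullback.
\end{defi}

Cells around $y$ exist. In situation (A), take $r=0$, and take $T=1/(z-c)$ if $|y-c|$ is larger than all of $|E^\times|$. In situation (G), take $Q=T$.

\begin{rem}\label{monomial}
In situation (A), let $u\in\A(Y)$ and $n\in\Z$ satisfy $|u(e)||t|^n<1$. Then we can shrink $C$ so that $|u||T|^n<1$ on $C(k)$. If $n=0$ or $u(e)=0$ it suffices to localize. Otherwise we localize so that $u=s^{-n}$ with $s\in\A(Y)^\times$. The inequality becomes $|T|<|s|$ or $|s|<|T|$. If it is not implied by $|r|<|T|<1$ after localizing, we replace $(r,T)$ by $(r/s,T/s)$ in the first case and by $(s,T)$ in the second. In what follows, shrinking a cell of type (A) only changes $T$ by a factor in $\A(Y)^\times$.
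\end{rem}

\begin{rem}\label{expansion}
In situation (G), the function $Q$ makes $C$ a finite free covering of the product of $Y$ with the unit circle, with basis $1,T,\dots,T^{m-1}$. So each $f\in\OO(C)$ has an expansion
\[ f=\sum_{n\in\Z}\ \sum_{0\leq i<m}a_{n,i}\,T^iQ^n,\]
where $(a_{n,i})$ is a null family in $\OO(Y)$. For $x\in Y(k)$, the reductions of the functions $T^iQ_x^n$ are linearly independent in $\kt(T)$. Hence the supremum norm of $f_x$ on the fibre $C_x$ is $\|f_x\|=\max|a_{n,i}(x)|$. In situation (D) the same holds for the Taylor expansion.
\end{rem}

\begin{rem}\label{charpoly}
In situation (R), let $f\in\OO(C)$. For $x\in Y(k)$ put
\[\chi_f(x;U)=\prod_\zeta\big(U-f(x,\zeta)\big),\qquad \psi_f(x;U,U')=\prod_\zeta\big(U-\zeta-U'f(x,\zeta)\big),\]
where $\zeta$ runs through the roots of $P_x$ with multiplicities. The coefficients of these polynomials are analytic on $Y$. Indeed, above an affinoid domain with algebra $A$, lift $f$ to the finite free $A$-algebra $A[z]/(P)$, and take the characteristic polynomials of multiplication by $f$ and by $z+U'f$. These glue because $Y$ is reduced. If $f\in\A(C)$, the coefficients belong to $\A(Y)$.
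\end{rem}

\subsection{Functions on a cell}
The next proposition is the heart of this section.

\begin{prop}\label{prep}
In situations \textup{(D)}, \textup{(A)} and \textup{(G)}, let $C$ be a cell around $y$ and $f\in\A(C)$. After shrinking $C$, either $f=0$, or
\[|f|=|u|\,|T|^n\quad\text{on }C(k)\]
for some $u\in\A(Y)^\times$ and $n\in\Z$, with $n=0$ in situations \textup{(D)} and \textup{(G)}.
\end{prop}

\begin{proof}
\emph{Situation} (D). Write $f=\sum_{n\geq0}a_nT^n$ and take $d$ as in lemma \ref{slopes}(2). If $a_0,\dots,a_d$ vanish at $e$, then $f=0$ after localizing. Otherwise we localize so that one of them, say $a$, is invertible and satisfies $|a_n|\leq|a|$ for $n\leq d$, hence for all $n$. By property (N) for the family $(a_n/a)$, we may assume that $|a_n|<|a|$ on $Y(k)$ for all but finitely many $n$. Let $s$ be the largest index such that $|a_s(e)|=|a(e)|$. After imposing finitely many more relations, we have on $Y(k)$
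\[ |a_n|\leq|a_s|\neq0\ \text{ for all }n,\qquad |a_n|<|a_s|\ \text{ for }n>s.\]

Let $A$ be the algebra of an affinoid domain of $Y$, with its supremum norm. By the maximum principle, $f/a_s\in A\{T\}$ is distinguished of order $s$. By Weierstrass preparation over $A$ \cite[1.3]{Mar}, it is the product of a unit of $A\{T\}$ and a monic polynomial $P\in A[T]$ of degree $s$. At each $k$-point $x$ this is the usual preparation, so the roots of $P_x$ lie in $k^\circ$ and
\begin{equation}\label{weier}
|f(x,T)|=|a_s(x)|\,|P_x(T)|\qquad\text{for all }T\in k^\circ.
\end{equation}
Equation \eqref{weier} determines the roots of $P_x$ with their multiplicities, so it characterizes $P_x$ among monic polynomials of degree $s$. Thus the local polynomials glue, and their coefficients are definable: $P\in\A(Y)[T]$.

As $E$ is algebraically closed, we may localize so that $P=\prod(T-\alpha_i)$ with $\alpha_i\in\A(Y)$. By the definition of (D), there are $\gamma\in E$ and $\delta\in E^\times$ such that $|t-\gamma|=|\delta|$ is smaller than $1$ and than all $|t-\alpha_i(e)|$. We localize so that $|\gamma|\leq1$, $0<|\delta|<1$ and $|\delta|<|\gamma-\alpha_i|$ on $Y(k)$. On the cell $\{|T-\gamma|\leq|\delta|\}$ we get $|f|=|a_sP(\gamma)|$.

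\smallskip
\emph{Situation} (A), \emph{when $|t|$ is smaller than all of $|E^\times|$}. Then $r(e)=0$, and we may assume $r=0$. Write $f=\sum a_nT^n$ and apply lemma \ref{slopes}(2). If $a_i(e)=0$ for all $|i|\leq d$, then $f=0$ after localizing. Otherwise let $n$ be the least index with $a_n(e)\neq0$. Choose $s\in E$ with $0<|s|<1$ and $|sa_i(e)|<|a_n(e)|$ for $|i|\leq d$. We localize so that these inequalities hold on $Y(k)$ and $a_i=0$ for $i<n$. Then $|sa_i|<|a_n|$ for all $i$, so $|f|=|a_n||T|^n$ on the cell $\{0<|T|<|s|\}$.

\smallskip
\emph{Situation} (A), \emph{in the remaining case}. After shrinking, we may assume $r=\mu^2$ with $\mu\in\A(Y)^\times$. Write $f=\sum a_nT^n$ and take $d$ as in lemma \ref{slopes}(1). Choose $\lambda\in k$ with $|\lambda|=1$ such that the $\lambda^i$, for $|i|\leq3d$, have distinct residues. For $|n|\leq d$, let $L_n(Z)=\sum_j\ell_{n,j}Z^j\in k^\circ[Z]$ be the Lagrange polynomial with $L_n(\lambda^n)=1$ and $L_n(\lambda^i)=0$ for $|i|\leq3d$, $i\neq n$. Denoting by $f(\lambda^j\mu)$ the restriction of $f$ to the section $T=\lambda^j\mu$, we put
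\[ b_n=\mu^{-n}\sum_j\ell_{n,j}\,f(\lambda^j\mu)\in\A(Y),\qquad R=\sum_{|n|\leq d}b_nT^n.\]
By construction
\begin{equation}\label{error}
(b_n-a_n)\mu^n=\sum_{|i|>3d}L_n(\lambda^i)\,a_i\mu^i.
\end{equation}
Fix $x\in Y(k)$ with $f_x\neq0$, and write $\theta=|\mu(x)|$ and $\nu(\sigma)=\|f_x\|_\sigma$. By lemma \ref{slopes}(1),
\[\theta^{d}\,\nu(\theta)\leq\nu(\sigma)\leq\theta^{-d}\,\nu(\theta)\qquad\text{for }\theta^2<\sigma<1.\]
In the inequality $|a_i(x)|\theta^i\leq\nu(\sigma)(\theta/\sigma)^i$, let $\sigma$ tend to $1$ if $i>0$ and to $\theta^2$ if $i<0$. This gives $|a_i(x)|\theta^i\leq\theta^{|i|-d}\nu(\theta)$. So \eqref{error} has absolute value at most $\theta^{2d+1}\nu(\theta)$ at $x$. For $|n|\leq d$ and $\theta^2<\sigma<1$ we deduce
\[|b_n(x)-a_n(x)|\,\sigma^n\leq\theta^{d+1}\nu(\theta)\leq\theta\,\nu(\sigma).\]
Together with lemma \ref{slopes}(1), this yields
\begin{equation}\label{approx}
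\|f_x-R_x\|_\sigma<\|f_x\|_\sigma\qquad\text{whenever }f_x\neq0\text{ and }|r(x)|<\sigma<1.
\end{equation}
In particular $f_x=0$ if and only if $R_x=0$. So if all the $b_n$ vanish at $e$, then $f=0$ after localizing. Otherwise, since $|E^\times|$ is divisible and does not contain $|t|$, one of the values $|b_n(e)||t|^n$ is strictly larger than the others. By remark \ref{monomial}, we can shrink $C$ so that $b_n$ is invertible and the term $b_nT^n$ strictly dominates the other terms of $R$ on $C(k)$. Then $|f|=|b_n||T|^n$ by \eqref{approx}.

\smallskip
\emph{Situation} (G). As $\kt$ is infinite, there is $\gamma\in k^\circ$ with $|Q(e,\gamma)|=1$. We localize so that $C$ contains $\{|T-\gamma|<1\}$. For $x\in Y(k)$, the norm $\|f_x\|$ is the maximum of the absolute values of the Taylor coefficients of $f_x$ at $\gamma$. Indeed, if $\|f_x\|=1$, these coefficients lie in $k^\circ$ and reduce to the Taylor coefficients of a non-zero rational function. By lemma \ref{slopes}(2), $\|f_x\|$ is therefore the maximum of the absolute values at $x$ of finitely many elements of $\A(Y)$. After localizing, either $f=0$, or $\|f_x\|=|u(x)|$ for all $x\in Y(k)$, with $u\in\A(Y)^\times$.

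In the second case, we apply property (N) to the coefficients $a_{n,i}/u$ of remark \ref{expansion}. After localizing, there is $N$ such that $|a_{n,i}|<|u|$ on $Y(k)$ for $|n|\geq N$. Put $g=Q^Nf/u$. On each fibre, $g$ has norm $1$, and its reduction is a polynomial of degree less than $2Nm$.

Choose $2Nm$ elements $\gamma_j\in k^\circ$ with distinct residues and $|Q(e,\gamma_j)|=1$, and localize so that $C$ contains the sections $T=\gamma_j$. Let $R=\sum R_iT^i\in\A(Y)[T]$ be the polynomial of degree less than $2Nm$ which agrees with $g$ on these sections. Its coefficients are bounded by $1$, and on each fibre it has the same reduction as $g$. So $\max|R_i|=1$ on $Y(k)$, hence at $e$, and $|g-R|<1$ on $C(k)$.

Let $s$ be the largest index with $|R_s(e)|=1$. We localize so that $|R_s|=1$ and $|R_i|<1$ for $i>s$, and we put $Q_1=R_s^{-1}\sum_{i\leq s}R_iT^i$. Since $t$ has transcendental residue, $\{|Q(T)Q_1(T)|=1\}$ is a cell around $y$. It is contained in $C$, and on it $|g|=1$, that is, $|f|=|u|$.
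\end{proof}

\begin{prop}\label{cells}
In each of the four situations, let $e_0\in E^n$ and let $X$ be a piece containing $(e_0,y)$. There are a localization $\pi:(Y,e)\to(\Aff^n,e_0)$ and a cell $C\subseteq Y\times\Aff^1$ around $y$ such that $\pi\times\mathrm{id}$ maps $C$ into $X$.
\end{prop}

\begin{proof}
We use induction on the construction of $X$; any cell works for $X=\Aff^{n+1}$. Let $X$ be cut out in $X_0$ by one condition on $f,g\in\A(X_0)$, and let $C$ be a cell which maps into $X_0$. We view $f$ and $g$ as elements of $\A(C)$. By lemma \ref{factor}, it suffices to shrink $C$ so that the condition holds on $C(k)$.

\emph{Situations} (D), (A), (G). We apply proposition \ref{prep} to $f$ and then to $g$. Each of them is now either zero, or without zeros on $C(k)$ and hence non-zero at $(e,y)$. This settles the condition $f=0$. If the condition is an inequality, then $g$ is not zero, and we may assume that $f$ is not zero either. So $|f/g|=|u||T|^j$ on $C(k)$, and at $(e,y)$. If $j=0$, the condition is an inequality on $u$ which holds at $e$, and we localize. If $j\neq0$, we are in situation (A), so $|u(e)||t|^j\neq1$. Therefore $|u(e)||t|^j<1$, and remark \ref{monomial} applies.

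\emph{Situation} (R). The formulas of remark \ref{charpoly} are first-order, so they hold at $e$, with $\zeta$ running through the conjugates of $y$ in $M$. The polynomials $\chi_f(e;U)$ and $\psi_f(e;U,U')$ have coefficients in $E$. By the first one, the $f(e,\zeta)$ lie in the algebraic closure $\overline{E}$ of $E$ in $M$. An $E$-automorphism $\tau$ of $\overline{E}$ permutes the linear factors of the second one, so $\tau(f(e,\zeta))=f(e,\tau\zeta)$. The same holds for $g$. By lemma \ref{hensel}, $\tau$ preserves absolute values. So the condition defining $X$, which holds at $(e,y)$, holds at $(e,\zeta)$ for every root $\zeta$.

This can be expressed on the base. The function $f$ vanishes at all roots if and only if the non-leading coefficients of $\chi_f$ vanish. The function $g$ vanishes at no root if and only if the constant coefficient of $\chi_g$ is non-zero, and in that case we localize so that $h=f/g\in\A(C)$. Then $|h|<1$ (respectively $|h|\leq1$) at all roots if and only if the non-leading coefficients of $\chi_h$ have absolute value less than $1$ (respectively at most $1$). In each case we obtain finitely many relations which hold at $e$, and we localize.
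\end{proof}

\subsection{Elimination of quantifiers}
We first remove the assumption (N).

\begin{prop}\label{propN}
Every algebraically closed substructure of $M$ has property \textup{(N)}.
\end{prop}

\begin{proof}
Step 1. We show that if $E$ has property (N), then so does $E\langle y\rangle$, in each of the four situations. Consider a pointed piece over $E\langle y\rangle$, with a null family $(h_j)$ bounded by $1$. Its marked point is the value at some $(e_0,y)$ of a tuple of definable analytic functions. By lemma \ref{factor}(2) and proposition \ref{cells}, it has a localization $(C,(e,y))$ where $C$ is a cell. So we may assume that $h_j\in\OO(C)$.

We attach to each $h_j$ some analytic functions on $Y$:
\begin{itemize}
\item in situation (R), the non-leading coefficients of $\chi_{h_j}$;
\item in situations (D) and (G), all the coefficients of the expansion of remark \ref{expansion};
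\item in situation (A), the constant Laurent coefficient.
\end{itemize}
These functions are bounded by $1$, and as $j$ varies they form a null family. In the first two items this holds because the part of $C$ above an affinoid domain $V$ of $Y$ is affinoid. In the third it holds because this part contains the product of $V$ with a circle.

If all the functions attached to $h_j$ have absolute value less than $1$ at $x\in Y(k)$, then $|h_j|<1$ on $C_x(k)$. This is clear in the first two items. In the third, a non-constant monomial which is bounded by $1$ on an open annulus has absolute value less than $1$ at each of its points. So property (N) for $E$ gives the required localization.

Step 2. Let $E'$ be an algebraically closed substructure. By Zorn's lemma it contains a substructure $E$ which is maximal with property (N). By step 1 in situation (R), $E$ is algebraically closed. By step 1 in the other situations, $E=E'$.
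\end{proof}

\begin{theo}\label{qe}
If $\K$ has bounded slopes, then $\Kan$ eliminates quantifiers and is $C$-minimal. In particular, the image of a constructible set under a coordinate projection is constructible.
\end{theo}

\begin{proof}
As all elements of $k$ are named, the models of the theory of $\Kan$ are its elementary extensions. Let $M,M'$ be two of them, $E$ a substructure of $M$, and $\iota:E\to M'$ an embedding. Let $y\in M\setminus E$, and assume that $y$ is algebraic over $E$ or that $E$ is algebraically closed. By proposition \ref{propN}, we are in one of the four situations.

\emph{Claim. If $\iota$ extends to an embedding of valued fields $E(y)\to M'$ which sends $y$ to $y'$, then it extends to an embedding of structures $E\langle y\rangle\to M'$ which sends $y$ to $y'$.}

Let $X$ be a piece containing $(e_0,y)$, and take $\pi$, $(Y,e)$ and $C$ as in proposition \ref{cells}. Since $\iota$ is an embedding, $\iota(e)\in Y$ and $\pi(\iota(e))=\iota(e_0)$. The fibre of $C$ at $e$ is defined by a quantifier-free formula of valued fields with parameters in $E$, and $\iota$ transforms it into the formula defining the fibre at $\iota(e)$. Hence $(\iota(e),y')\in C$, and so $(\iota(e_0),y')\in X$. By lemma \ref{boolean}, each quantifier-free formula satisfied by $(e_0,y)$ is satisfied by $(\iota(e_0),y')$. This proves the claim.

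To prove quantifier elimination, it suffices to extend $\iota$ to $M$ when $M'$ is $|M|^+$-saturated. By Zorn's lemma we may assume that $\iota$ has no proper extension. If $E\neq M$, choose $y\in M\setminus E$, algebraic over $E$ if possible. Algebraically closed non-trivially valued fields eliminate quantifiers \cite{Rob}, so by saturation there is an element $y'$ as in the claim. This contradicts maximality.

For $C$-minimality, let $E$ be a model, and let $M=M'$ be an $|E|^+$-saturated elementary extension of it. By the claim and quantifier elimination, two elements of $M$ which have the same type over $E$ in the language of valued fields have the same type over $E$ in the language of $\Kan$. By compactness, each definable subset of the line in $E$ is definable in the valued field $E$. So it is a finite boolean combination of balls \cite{HM,MS}.

The last assertion follows from lemma \ref{boolean}.
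\end{proof}

\section{The dichotomy}\label{s4}

\subsection{Equivalence of the tameness conditions}

\begin{theo}\label{main}
Let $\F$ be a set of analytic functions on semialgebraic domains. The following conditions are equivalent, and they imply that every set definable in $k_\F$ is constructible.
\begin{enumerate}
\item $k_\F$ is $C$-minimal.
\item $k_\F$ is uniformly finite.
\item $k_\F$ has bounded slopes.
\end{enumerate}
If $\kt$ has positive characteristic, they are also equivalent to each of the following.
\begin{enumerate}
\setcounter{enumi}{3}
\item $k_\F$ is NIP.
\item $k_\F$ does not interpret arithmetic.
\end{enumerate}
\end{theo}

\begin{proof}
$(1)\Rightarrow(2)$. In every elementary extension, a definable subset of the line is finite if and only if its interior is empty. So finiteness is a definable condition in families, and compactness gives a bound.

$(2)\Rightarrow(3)$ is lemma \ref{uf}.

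$(3)\Rightarrow(1)$. For $\K=k_\F$, the structures $\K$ and $\Kan$ have the same definable sets. So theorem \ref{qe} gives (1), and with lemma \ref{boolean} it gives the assertion on constructible sets.

$(1)\Rightarrow(4)$. $C$-minimal theories are NIP \cite{MS}.

$(4)\Rightarrow(5)$. Arithmetic has the independence property, and NIP passes to interpretable structures.

$(5)\Rightarrow(3)$, in positive residue characteristic, is theorem \ref{wild}.
\end{proof}

\begin{rem}
The functions which describe a constructible set are analytic and definable, but in general they are not obtained from $\F$ by composition and division. Some enlargement of the language is already necessary when $\F$ is the set of all strictly convergent series \cite{CL17}.
\end{rem}

\subsection{Which functions are tame}
From now on $\kt$ has characteristic $p>0$.

\begin{cor}\label{entire}
Let $\K$ be any expansion of the valued field $k$ which does not interpret arithmetic.
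\begin{enumerate}
\item Every definable analytic function on $\Aff^n$ is a polynomial.
\item Every definable analytic function on $\B^m\times\D^n$ is bounded, and the supremum of the absolute values of its Taylor coefficients is attained.
\end{enumerate}
\end{cor}

\begin{proof}
By theorem \ref{wild}, $\K$ has bounded slopes, so lemma \ref{slopes}(2) is available.

(1) Apply it to $f(x/T)$ on $\Aff^n\times\{0<|T|<1\}$. The coefficient of $T^{-j}$ is the homogeneous component of $f$ of degree $j$, and it vanishes for $j>d$.

(2) Apply it to $f(x,Tx')$ on $(\B^m\times\B^n)\times\D$. The coefficient of $T^j$ is the component $f_j$ of $f$ of degree $j$ in $x'$, and we get $\|f_j\|\leq\max_{i\leq d}\|f_i\|$ for the Gauss norms. Each $f_i$ is strictly convergent, so its norm is attained by a coefficient.
\end{proof}

Let $K$ be a complete discretely valued subfield of $k$. The ring $S_{m,n}(K^\circ,k)$ of separated power series \cite{Lip,LR00} consists of bounded analytic functions on $\B^m\times\D^n$, and it contains $K\otimes_{K^\circ}K^\circ\{x\}[[x']]$. The expansion of $k$ by all these series is $C$-minimal, by a theorem of Lipshitz and Robinson (\cite{LR98}; see also \cite[Theorem 4.6]{CH}). Over $K$, this theorem cannot be extended.

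\begin{cor}\label{discrete}
Let $\F$ be a set of analytic functions on spaces $\B^m\times\D^n$, with Taylor coefficients in $K$. If each element of $\F$ is bounded, then $\F$ consists of separated power series and $k_\F$ is $C$-minimal. Otherwise $k_\F$ interprets arithmetic.
\end{cor}

\begin{proof}
A bounded function with coefficients in $K$ lies in $K\otimes_{K^\circ}K^\circ\{x\}[[x']]$, so the first assertion follows from the theorem just recalled. The second is corollary \ref{entire}(2).
\end{proof}

\begin{exem}
Each of the following functions interprets arithmetic when it is adjoined to the valued field.
\begin{enumerate}
\item Over $\Cp$, the function $\log(1+T)$ on $\D$, and the logarithm of any Lubin--Tate group. They are unbounded.
\item Over $\Cp$, the bounded function $\sum_{n\geq1}c_nT^n$ on $\D$, where $|c_n|=|p|^{1/n}$. The supremum of the $|c_n|$ is not attained.
\item In characteristic $p$, the Carlitz exponential. It is entire and is not a polynomial.
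\item The theta function $\sum_{n\in\Z}q^{n(n-1)/2}(-T)^n$ on $\{T\neq0\}$, for $0<|q|<1$. It has infinitely many terms of negative degree, so lemma \ref{slopes}(2) and theorem \ref{wild} apply.
\end{enumerate}
On the other hand, if $\varpi^{p-1}=-p$ in $\Cp$, then $\exp(\varpi T)$ has coefficients in $\Z_p[\varpi]$. So the $p$-adic exponential on its whole disc of convergence is on the $C$-minimal side.
\end{exem}

Over a Hahn field there is a maximality statement with no restriction on the coefficients. Let $k=\kt((\varpi^\Gamma))$, where $\Gamma$ is a non-zero divisible subgroup of $\mathbb{R}$. Let $H_n=\kt[[x_1,\dots,x_n]]((\varpi^\Gamma))$ be the ring of Hahn series with coefficients in $\kt[[x_1,\dots,x_n]]$. Its elements are bounded analytic functions on $\D^n$.

\begin{cor}
Let $\K$ be an expansion of this Hahn field which defines the elements of $H_n$ and does not interpret arithmetic. Then $\A(\D^n)=H_n$.
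\end{cor}

\begin{proof}
Let $f\in\A(\D^n)$. It is bounded by corollary \ref{entire}. Like every space of Hahn series, $H_n$ is spherically complete, so some $g\in H_n$ minimizes the Gauss norm $\|f-g\|$. Suppose that $f\neq g$. By corollary \ref{entire}, $\|f-g\|=|a|$ for some $a\in k^\times$. Let $h\in\kt[[x_1,\dots,x_n]]\subseteq H_n$ be the coefficientwise reduction of $(f-g)/a$. All the coefficients of $f-g-ah$ have absolute value less than $|a|$. By corollary \ref{entire} again, their supremum is attained, so $\|f-g-ah\|<|a|$. This contradicts the choice of $g$.
\end{proof}

\end{document}
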